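\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\mm}{\mathbf m}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\LIP}{\operatorname{LIP}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove a differentiation theorem for $L_1$-valued Lipschitz maps on an arbitrary PI space. At almost every point, each blow-up of the induced pseudometric is an integral of pseudometrics of rank one, each of which involves a single cotangent direction. In the opposite direction, we show that a space of finite Nagata dimension bilipschitz embeds in $L_1$ if it carries a Lipschitz function whose level sets contain no rectifiable curve in any limit of rescalings. This extends the embedding theorem of Cheeger and Kleiner.

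As a consequence we solve the $L_1$ embedding problem for periodic self-similar inverse limits of cube complexes, in every dimension. Such a space embeds in $L_1$ if and only if it embeds in the product of finitely many of its rank one quotients. For higher dimensional Laakso spaces this becomes an elementary condition on the gluing set.
\end{abstract}

\title[PI spaces and $L_1$]{Differentiation, rank one quotients, and bilipschitz embedding of PI spaces in $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\tableofcontents}

\section{Introduction}
\label{s:intro}

This paper is concerned with the question of which PI spaces, i.e.\ doubling metric measure spaces with a Poincar\'e inequality \cite{HK}, bilipschitz embed in $L_1$. For targets with the Radon-Nikodym Property the corresponding question is well understood. Lipschitz maps are differentiable, so an embedding forces the space to be infinitesimally Euclidean; see \cite{Ch,CK1} and, for a recent extension, \cite{CES}. For $L_1$ differentiability fails, and both answers occur. The inverse limits of graphs constructed in \cite{CK5}, which include Laakso spaces \cite{La}, embed in $L_1$ by \cite{CK4}. The Heisenberg group does not \cite{CK2,CK3}. Neither do the other nonabelian Carnot groups \cite{EGLNN}, nor a two-dimensional relative of the Laakso spaces found by Lee and Sidiropoulos \cite{LeSi}. Each of these negative results rests on an analysis of finite perimeter sets, or monotone sets, in the particular space. We show that there is a single mechanism behind them, which operates in every PI space.

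Let $(U,\phi)$ be a chart of a PI space $X$, with $\phi:X\to\R^n$. Thus a Lipschitz function $u$ has a derivative $Du\in\R^n$ almost everywhere on $U$. If $Y$ is a blow-up of $X$ at a generic point of $U$, then $\phi$ blows up to a map $\psi:Y\to\R^n$, and $D$ blows up to an operator $\hat D$ on Lipschitz functions on $Y$; see Section \ref{s:blowup}. For a unit vector $\xi\in\R^n$ put
\begin{equation}
\label{e:dxi}
d_\xi(y,z)=\sup\{w(y)-w(z)\;\mid\;\hat Dw\in[-\xi,\xi]\text{ a.e.},\ \LIP w\le C_0\}.
\end{equation}
Here $[-\xi,\xi]$ is a line segment, and $C_0$ depends only on $X$ and the chart. Informally, $d_\xi$ is what remains of the metric when motion orthogonal to $\xi$ costs nothing. We call $(Y,d_\xi)$ a {\bf rank one quotient} of $Y$. Our first main result is the following.

\begin{theorem}
\label{t:diff}
Let $(X,d,\mu)$ be a PI space, let $(U,\phi)$ be a chart with $\phi:X\to\R^n$, and let $F:X\to L_1$ be Lipschitz. For almost every $x\in U$ there is a finite measure $\sigma_x$ on $S^{n-1}$ with the following property. If $(Y,\psi)$ is any blow-up of $(X,\phi)$ at $x$, and $\rho$ is the corresponding blow-up of the pseudometric $\|F(y)-F(z)\|$, then
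$$
\rho=\int_{S^{n-1}}\rho_\xi\,d\sigma_x(\xi),
$$
where for $\sigma_x$-a.e.\ $\xi$, $\rho_\xi$ is an $L_1$-pseudometric on $Y$ such that
\begin{equation}
\label{e:sandwich}
|\xi\cdot(\psi(y)-\psi(z))|\le\rho_\xi(y,z)\le d_\xi(y,z)\qquad(y,z\in Y).
\end{equation}
\end{theorem}

So if $X$ embeds in $L_1$, the metric of a generic blow-up can be recovered, up to a bounded factor, from its rank one quotients. In a Carnot group the two sides of (\ref{e:sandwich}) coincide, which gives the nonembedding theorems of \cite{CK2,EGLNN}. In a Laakso space $n=1$ and there is no obstruction. Previously, the differentiation theory available for general PI spaces described $\rho$ only along certain lines \cite{CKS}.

Our second main result is an embedding theorem in rank one. A {\bf $\delta$-chain} is a finite sequence of points in which consecutive terms are at distance at most $\delta$. Given a Lipschitz function $\phi:X\to\R$, let $\kappa(N)$ be the supremum of $d(y_0,y_N)/\delta$, over all $\delta>0$ and all $\delta$-chains $y_0,\dots,y_N$ on which $\phi$ oscillates by at most $\delta$. Clearly $\kappa(N)\le N$. The function $\phi$ is {\bf Lipschitz light} \cite{CK4} when $\kappa$ is bounded. We call it {\bf asymptotically light} if $\kappa(N)=o(N)$. Equivalently, no limit of rescalings of $(X,\phi)$ contains a nonconstant rectifiable curve on which the function is constant (Remark \ref{r:tangents}).

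\begin{theorem}
\label{t:embed}
A metric space of finite Nagata dimension, in particular a doubling space, which carries an asymptotically light function admits a bilipschitz embedding in $L_1$.
\end{theorem}

The Lipschitz light case is the main theorem of \cite{CK4}, which is also the source of the embeddings in \cite{BW,EJ}. That case is confined to spaces of topological dimension at most $1$, whereas Theorem \ref{t:embed} is not. For instance, it shows that the Kleiner-Schioppa space \cite{KS} of analytic dimension $1$ and topological dimension $2$ embeds in $L_1$. When $\phi$ is constant it reduces to the embeddability of snowflakes; compare \cite{As,TW}.

In \cite[Section 11]{CK5} Cheeger and Kleiner extended their construction of PI spaces to inverse systems of $n$-dimensional cube complexes. For these the necessary and the sufficient conditions meet. Let $X$ be such a limit, with first stage $\R^n$ and projection $\phi:X\to\R^n$. Let $X_\xi$ be the metric space obtained from $X$ by measuring a path by the total variation of $\xi\cdot\phi$ along it. Precise definitions are given in Sections \ref{s:blowup} and \ref{s:cubes}.

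\begin{theorem}
\label{t:cubes}
Let $X$ be the limit of an admissible inverse system of cube complexes over $\R^n$ which is periodic and self-similar. The following are equivalent.
\begin{enumerate}
\item $X$ bilipschitz embeds in $L_1$.
\item Some subset of $X$ of positive measure bilipschitz embeds in $L_1$.
\item There are nonzero $\xi_1,\dots,\xi_N\in\Z^n$ for which the canonical map $X\to X_{\xi_1}\times\dots\times X_{\xi_N}$ is bilipschitz.
\item $X$ bilipschitz embeds in a finite product of spaces, each of which admits a Lipschitz light map to $\R$.
\end{enumerate}
\end{theorem}

By \cite{CK4}, the factors in (4) are bilipschitz to subsets of inverse limits of graphs. Thus in this class, embedding in a product of one-dimensional examples is the only way to embed in $L_1$.

Here is a concrete case. Let $A\subset\R^n$ be a periodic union of $(n-1)$-faces of the grid of mesh $1/m$, as in Section \ref{s:examples}. Let $X(A)$ be the Laakso-type space obtained from $\R^n$ by doubling along $A$, then along the preimage of $m^{-1}A$, and so on.

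\begin{corollary}
\label{c:laakso}
The space $X(A)$ bilipschitz embeds in $L_1$ if and only if there is a finite set $\Xi\subset\Z^n\setminus\{0\}$ such that every point of $\R^n\setminus A$ lies on a hyperplane which misses $A$ and has a normal vector in $\Xi$.
\end{corollary}

The proof of Theorem \ref{t:diff} uses neither cut measures nor sets of finite perimeter. Although $F$ has no derivative with values in $L_1$, at almost every point it has one which is an $\R^n$-valued measure on the underlying probability space. The polar decomposition of this measure sorts the coordinates of $F$ by direction. This takes the place of the constant normal property of blown-up boundaries, which goes back to De Giorgi and is central in \cite{AKL,CK2,EGLNN}. For Theorem \ref{t:embed}, we first construct many functions which are of class $C^{1,\alpha}$ with respect to $\phi$. We then use them to perturb $\phi$ randomly at every scale, in such a way that the derivative is a positive martingale. This is a multiplicative cascade in the spirit of \cite{KP}, and it replaces the diffusion of monotone cuts in \cite{CK4}.

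The two general theorems do not add up to a characterization for all PI spaces; see Remark \ref{r:null}.

\subsection*{Organization of the paper}
Section \ref{s:prelim} recalls standard facts. In Section \ref{s:derivative} we define the derivative of an $L_1$-valued map. In Section \ref{s:blowup} we prove Theorem \ref{t:diff}, together with a version for self-similar spaces.

Sections \ref{s:smooth} and \ref{s:cascade}, which are independent of the preceding two, contain the proof of Theorem \ref{t:embed}.

Theorem \ref{t:cubes} is proved in Section \ref{s:cubes}. In Section \ref{s:examples} we prove Corollary \ref{c:laakso} and discuss Carnot groups and the Kleiner-Schioppa space.

\section{Preliminaries}
\label{s:prelim}

We write $\LIP u$ for the Lipschitz constant of $u$, and $\Lip u$ for its pointwise Lipschitz constant. Vectors in $\R^n$ carry the Euclidean norm.

\subsection{PI spaces and charts}
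A {\bf PI space} is a complete metric space $(X,d)$ with a doubling measure $\mu$ which satisfies a $(1,p)$-Poincar\'e inequality for some $p<\infty$. It suffices to have both conditions for radii at most $1$. A {\bf chart} is a Borel set $U$ together with a Lipschitz map $\phi:X\to\R^n$, such that for each Lipschitz $u:X\to\R$ and a.e.\ $x\in U$ there is a unique $Du(x)\in\R^n$ with
$$
u(y)-u(x)=Du(x)\cdot(\phi(y)-\phi(x))+o(d(x,y)).
$$
By \cite{Ch}, countably many charts cover almost all of $X$. After subdividing them, we may and do require of a chart that for some constant $\Lambda$ and all $u$,
\begin{equation}
\label{e:chart}
\Lambda^{-1}|Du|\le\Lip u\le\Lambda|Du|\qquad\text{a.e.\ on }U.
\end{equation}
We set $Du=0$ off $U$. The operator $D$ is linear and satisfies the Leibniz rule. It is also {\bf weak* continuous}: if $u_k\to u$ pointwise and $\sup_k\LIP u_k<\infty$, then $Du_k\to Du$ weak* in $L_\infty$. This follows from the reflexivity of the Sobolev spaces \cite[Section 4]{Ch}; see also \cite{Sc1}.

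\subsection{$L_1$-pseudometrics}
An {\bf $L_1$-pseudometric} is one induced by a map into some $L_1$ space. On a finite set these form a closed convex cone \cite{DL}. A pseudometric is an $L_1$-pseudometric if its restrictions to finite subsets are. Likewise, a metric space embeds in an $L_1$ space with distortion $C$ if all its finite subsets do \cite{BDK}. For a separable space the target can be taken to be $L_1(\Omega)$, where $\Omega=\{0,1\}^{\N}$ carries the uniform measure.

\subsection{Nagata dimension}
A metric space has {\bf finite Nagata dimension} if there are $c$ and $M_0$ such that for every $s>0$ it has a cover by sets of diameter at most $cs$, with no set of diameter at most $s$ meeting more than $M_0$ members of the cover. Doubling spaces have this property \cite{LS}, and so do spaces with a Lipschitz light map to $\R$ \cite{Da}. Given such a cover $\{V_i\}$, normalize the functions $(s/2-\dist(\cdot,V_i))^+$ to have sum $1$. This shows that there is an $M\ge1$ for which the following holds.
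\begin{equation}
\label{e:P}
\parbox{0.84\textwidth}{For each $r>0$ there is a partition of unity $\{\chi_i\}$ with $\LIP\chi_i\le M/r$, such that the sets $S_i=\{\chi_i>0\}$ have diameter at most $r$, and each point lies in at most $M$ of them.}
\end{equation}
We call this a {\bf partition of unity at scale $r$}. Property (\ref{e:P}) passes to subsets. We will also use the fact that a Lipschitz map from a subset of a doubling space to a Banach space has a Lipschitz extension \cite{LS}.

\section{The derivative of an $L_1$-valued map}
\label{s:derivative}

In this section and the next we fix a PI space $X$, a chart $(U,\phi)$, and a Lipschitz map $F:X\to L_1(\Omega)$. We define the measure $\sigma_x$ and specify the points at which Theorem \ref{t:diff} will hold.

Let $\mathcal P_j$ be the partition of $\Omega$ into cylinders of generation $j$. For each of the countably many clopen sets $E\subset\Omega$, define a real-valued Lipschitz function by
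$$
F_E(y)=\int_EF(y).
$$
For a.e.\ $y$, the set function $E\mapsto DF_E(y)$ is finitely additive. For every choice of signs, $\sum_{I\in\mathcal P_j}\pm F_I$ has Lipschitz constant at most $\LIP F$. Applying (\ref{e:chart}) one coordinate at a time, we get
$$
\sum_{I\in\mathcal P_j}|DF_I(y)|\le n\Lambda\LIP F\qquad\text{for a.e.\ $y$ and all $j$.}
$$
By the Riesz representation theorem there is an $\R^n$-valued Borel measure $\mm_y$ on $\Omega$ such that $\mm_y(E)=DF_E(y)$ for all clopen $E$. Write its polar decomposition as
$$
\mm_y=\xi_y\,\theta_y,\qquad\theta_y=|\mm_y|,\qquad\xi_y:\Omega\to S^{n-1},
$$
and put $\sigma_y=(\xi_y)_*\theta_y$. For a cylinder $I$, the function $y\mapsto\theta_y(I)$ is bounded. It is measurable, being the limit in $j$ of the sums of $|DF_J(y)|$ over $J\in\mathcal P_j$, $J\subset I$.

For $p\in\R^n$ and $t\ge|p|$, consider the solid ellipsoid
$$
K(p,t)=\{v\in\R^n\;\mid\;|v+p|+|v-p|\le2t\}.
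$$
It is symmetric, lies in the ball of radius $t$, and depends continuously on $(p,t)$ in the Hausdorff metric. If $|\xi|=1$ then $K(\xi,1)=[-\xi,\xi]$.

Fix a cylinder $I$. For clopen $E\subset I$ let $G_{I,E}=F_E-F_{I\setminus E}$. Then $\LIP G_{I,E}\le\LIP F$, and
\begin{equation}
\label{e:norming}
\|F(y)-F(z)\|_{L_1(I)}=\sup_E\,\bigl(G_{I,E}(y)-G_{I,E}(z)\bigr).
\end{equation}
Since $DG_{I,E}(y)+\mm_y(I)=2\mm_y(E)$ and $DG_{I,E}(y)-\mm_y(I)=-2\mm_y(I\setminus E)$, we have
\begin{equation}
\label{e:ellipse}
DG_{I,E}(y)\in K(\mm_y(I),\theta_y(I))\qquad\text{for a.e.\ $y$ and all $E$.}
\end{equation}
The point of (\ref{e:ellipse}) is that the right hand side does not depend on $E$.

The next lemma will allow us to integrate by parts in a blow-up. Compare \cite{CKS,Sc2}, where Alberti representations and derivations are blown up.

\begin{lemma}
\label{l:div}
For a.e.\ $x\in U$,
\begin{equation}
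\label{e:div}
\lim_{r\to0}\ \sup_w\ \frac1{\mu(B_r(x))}\Bigl|\int Dw\,d\mu\Bigr|=0,
\end{equation}
where $w$ ranges over the $1$-Lipschitz functions with $|w|\le r$ which vanish outside $B_r(x)$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $c>0$, a coordinate vector $e$, and a bounded set $Z$ of outer measure $\mu^*(Z)>0$ with the following property. Each point of $Z$ is the center of arbitrarily small closed balls $B$, each carrying a function $w_B$ as in the statement with $\int e\cdot Dw_B\,d\mu\ge c\mu(B)$.

By the Vitali covering theorem, for each $\delta>0$ we can choose finitely many disjoint such balls, of radius less than $\delta$ and total measure at least $\mu^*(Z)/2$. Let $w^\delta$ be the sum of the corresponding $w_B$. It is $2$-Lipschitz, satisfies $|w^\delta|\le\delta$, and is supported in a fixed bounded set. But $\int e\cdot Dw^\delta\,d\mu\ge c\mu^*(Z)/2$. As $\delta\to0$ this contradicts weak* continuity.
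\end{proof}

Call $x\in U$ {\bf good} if it is a density point of $U$ at which $\mm_x$ is defined and (\ref{e:div}) holds, and if for each cylinder $I$ the function $F_I$ is differentiable at $x$ and $x$ is a Lebesgue point of $y\mapsto(\mm_y(I),\theta_y(I))$. Almost every point of $U$ is good. By (\ref{e:ellipse}) and the continuity of $K$, at a good point we have, for each $I$,
\begin{equation}
\label{e:good}
\lim_{r\to0}\ \sup_E\ \frac1{\mu(B_r(x))}\int_{B_r(x)}\dist\bigl(DG_{I,E},K(\mm_x(I),\theta_x(I))\bigr)\,d\mu=0.
\end{equation}

\section{Blow-ups and the proof of Theorem \ref{t:diff}}
\label{s:blowup}

\subsection{The derivative on a blow-up}
Fix a good point $x$, scales $\lambda_k\to0$, and a nonprincipal ultrafilter. In this section all limits in $k$ are taken along the ultrafilter. Let $Y_k=(X,\lambda_k^{-1}d)$, based at $x$, and let $\nu_k=\mu/\mu(B_{\lambda_k}(x))$. The limit $(Y,\nu)$ is a doubling metric measure space, and every pointed measured Gromov-Hausdorff blow-up at $x$ arises in this way. For $y\in Y$ choose points $h_k(y)\in X$ representing $y$.

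If the functions $u_k$ are uniformly Lipschitz on $Y_k$ and $u_k(x)$ is bounded, we write $u_k\to u$, where $u(y)=\lim u_k(h_k(y))$. Every Lipschitz function on $Y$ is such a limit. If it has compact support, the $u_k$ can be taken to have uniformly bounded supports in $Y_k$. The {\bf blow-up} of a sequence $w_k$ which is uniformly Lipschitz on $X$ is
\begin{equation}
\label{e:blowup}
w(y)=\lim\lambda_k^{-1}\bigl(w_k(h_k(y))-w_k(x)\bigr).
\end{equation}
The map $\psi$ is the blow-up of $\phi$, and
$$
\rho(y,z)=\lim\lambda_k^{-1}\|F(h_k(y))-F(h_k(z))\|.
$$

Let $u_k\to u$. Let $\chi_k\to\chi$, with uniformly bounded supports. Since the functions $\lambda_kDu_k$ are uniformly bounded, there is $\hat Du\in L_\infty(Y,\nu;\R^n)$ such that for all such $\chi_k$,
$$
\int\chi\,\hat Du\,d\nu=\lim\int\chi_k\,\lambda_kDu_k\,d\nu_k.
$$
Apply (\ref{e:div}) to a fixed multiple of $\lambda_k\chi_ku_k$ and use the Leibniz rule. This gives
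\begin{equation}
\label{e:parts}
\int\chi\,\hat Du\,d\nu=-\int u\,\hat D\chi\,d\nu.
\end{equation}
The right hand side involves only $u$ and the sequence $\chi_k$. Hence $\hat Du$ does not depend on the choice of the $u_k$. By (\ref{e:parts}), $\hat D$ is also weak* continuous. Note that $\hat D(\xi\cdot\psi)=\xi$, because $x$ is a density point of $U$.

\begin{lemma}
\label{l:closed}
There is a constant $C_0$, depending only on $\Lambda$ and the doubling and Poincar\'e constants, with the following property. Let $K\subset\R^n$ be a compact convex set contained in the ball of radius $t\ge0$ about $0$. Let $w_k$ be uniformly Lipschitz on $X$, with blow-up $w$, and suppose that for every $R$,
$$
\int_{B_{R\lambda_k}(x)}\dist(Dw_k,K)\,d\nu_k\to0.
$$
Then $\hat Dw\in K$ almost everywhere, and $\LIP w\le C_0t$.
\end{lemma}

\begin{proof}
By convexity, $\int\chi\,\hat Dw\,d\nu\in K$ whenever $\chi\ge0$ and $\int\chi\,d\nu=1$. This gives the first claim.

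For the second, note that $\Lip w_k\le\Lambda(t+\dist(Dw_k,K))$ a.e.\ on $U$. Also $\Lip w_k$ is uniformly bounded, and $X\setminus U$ has density $0$ at $x$. So on balls of $Y_k$ which converge to a given ball of $Y$, the $L_p$ means of $\Lip w_k$ have limit at most $\Lambda t$. Passing to the limit in the Poincar\'e inequality, we find that the mean oscillation of $w$ on any ball of radius $s$ in $Y$ is at most $C\Lambda ts$. Summing over dyadic balls centered at two given points yields $\LIP w\le C_0t$.
\end{proof}

For $|p|\le1$, define $d_p$ as in (\ref{e:dxi}), with $K(p,1)$ in place of $[-\xi,\xi]$. This is a pseudometric bounded by $C_0$ times the metric of $Y$, and it agrees with (\ref{e:dxi}) when $|p|=1$. By the Arzel\`a-Ascoli theorem, the weak* continuity of $\hat D$ and the continuity of $K$,
\begin{equation}
\label{e:usc}
p\mapsto d_p(y,z)\quad\text{is upper semicontinuous.}
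\end{equation}

\begin{proof}[Proof of Theorem \ref{t:diff}]
For a cylinder $I$, put
$$
\rho_I(y,z)=\lim\lambda_k^{-1}\|F(h_k(y))-F(h_k(z))\|_{L_1(I)}.
$$
These are $L_1$-pseudometrics, they are additive in $I$, and $\rho_\Omega=\rho$. When $\theta_x(I)>0$ let $p_I=\mm_x(I)/\theta_x(I)$. We claim that
\begin{equation}
\label{e:cyl}
|\mm_x(I)\cdot(\psi(y)-\psi(z))|\le\rho_I(y,z)\le\theta_x(I)\,d_{p_I}(y,z),
\end{equation}
where the right hand side is read as $0$ if $\theta_x(I)=0$.

The first inequality holds because the blow-up of $F_I$ is $\mm_x(I)\cdot\psi$. For the second, use (\ref{e:norming}) to choose $E_k\subset I$ such that $w_k=G_{I,E_k}$ satisfies
$$
w_k(h_k(y))-w_k(h_k(z))\ge\|F(h_k(y))-F(h_k(z))\|_{L_1(I)}-\lambda_k/k.
$$
The blow-up $w$ of this sequence has $w(y)-w(z)=\rho_I(y,z)$. By (\ref{e:good}) and Lemma \ref{l:closed},
$$
\hat Dw\in K(\mm_x(I),\theta_x(I))\ \text{ a.e.},\qquad\LIP w\le C_0\theta_x(I).
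$$
Thus either $\theta_x(I)=0$ and $w$ is constant, or $w/\theta_x(I)$ is a competitor in the definition of $d_{p_I}$. This proves (\ref{e:cyl}).

It follows that $I\mapsto\rho_I(y,z)$ extends to a measure on $\Omega$ with bounded density with respect to $\theta_x$. Let $I_j(\omega)\in\mathcal P_j$ be the cylinder containing $\omega$. By the martingale convergence theorem, for $\theta_x$-a.e.\ $\omega$ we have $p_{I_j(\omega)}\to\xi_x(\omega)$, and the limit
$$
\rho^\omega(y,z)=\lim_{j\to\infty}\frac{\rho_{I_j(\omega)}(y,z)}{\theta_x(I_j(\omega))}
$$
exists for all $y,z$ in a fixed countable dense subset of $Y$. The quotients are uniformly Lipschitz, so the limit exists for all $y,z$. It is an $L_1$-pseudometric, and $\rho=\int\rho^\omega\,d\theta_x(\omega)$. By (\ref{e:cyl}) and (\ref{e:usc}), $\rho^\omega$ satisfies (\ref{e:sandwich}) with $\xi=\xi_x(\omega)$.

Finally, disintegrate $\theta_x$ with respect to the map $\xi_x$, and let $\rho_\xi$ be the average of $\rho^\omega$ over the fiber of $\xi$. Averaging preserves both (\ref{e:sandwich}) and the class of $L_1$-pseudometrics.
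\end{proof}

\subsection{Self-similar spaces}
When $X$ reappears in its own blow-ups, the conclusion can be stated on $X$ itself.

\begin{definition}
\label{d:ss}
Let $X$ be a PI space such that $(X,\phi)$ is a chart. We call it {\bf self-similar} if there is a constant $L$ such that for a.e.\ $x\in X$ there are $\lambda_k\to0$ and maps $h_k:X\to X$ with the following properties.
\begin{enumerate}
\item $L^{-1}\lambda_kd(y,z)\le d(h_k(y),h_k(z))\le L\lambda_kd(y,z)$, and $d(h_k(y),x)=O(\lambda_k)$ for each $y$.
\item $\phi\circ h_k-\lambda_k\phi$ is constant.
\item For each ball $B$ there is $C_B$ such that $(h_k)_*(\mu|_B)\le C_B\,\mu/\mu(B_{\lambda_k}(x))$ for all $k$.
\end{enumerate}
\end{definition}

\begin{corollary}
\label{c:ss}
Suppose that $X$ is self-similar, and that a subset of positive measure bilipschitz embeds in $L_1$. Then there is a finite measure $\sigma$ on $S^{n-1}$ such that $d$ is bilipschitz equivalent to $\int\rho_\xi\,d\sigma(\xi)$, where the $\rho_\xi$ are $L_1$-pseudometrics on $X$ with
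$$
|\xi\cdot(\phi(y)-\phi(z))|\le\rho_\xi(y,z)\le\sup\{u(y)-u(z)\mid u\text{ Lipschitz},\ Du\in[-\xi,\xi]\text{ a.e.}\}.
$$
\end{corollary}

\begin{proof}
Extend the embedding of the subset $Z$ to a Lipschitz map $F$ on $X$. Let $x$ be a good point which is a density point of $Z$ and at which Definition \ref{d:ss} applies. Define blow-ups of functions, and the pseudometric $\rho$, by the same formulas as above, but using the maps $h_k:X\to X$. They are now defined on $X$. By (2), the blow-up of $\phi$ is $\phi$ plus a constant. Since $\dist(h_k(y),Z)=o(\lambda_k)$, (1) shows that $\rho$ is bilipschitz equivalent to $d$.

Lemma \ref{l:closed} remains true with $(X,D,LC_0)$ in place of $(Y,\hat D,C_0)$. Indeed, (2) and (3) give $D(\lambda_k^{-1}w_k\circ h_k)=(Dw_k)\circ h_k$ a.e. By (3), the distance of this function from $K$ tends to $0$ in $L_1(B)$ for each ball $B$. Hence $Dw\in K$ a.e., by weak* continuity. Moreover, $w$ is the composition of the blow-up on $Y$ with the $L$-Lipschitz map $X\to Y$ induced by the $h_k$, so $\LIP w\le LC_0t$.

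The proof of Theorem \ref{t:diff} used only this lemma and weak* continuity, so it applies unchanged.
\end{proof}

\section{Smoothing with respect to an asymptotically light function}
\label{s:smooth}

In this section $X$ satisfies (\ref{e:P}) and $\phi:X\to\R$ is asymptotically light. After rescaling $\phi$ we assume that it is $1$-Lipschitz. All constants depend only on $M$ and on an upper bound for $\kappa$ which is $o(N)$. For functions $g,b$ on $X$, put
$$
R(g,b)(y,z)=g(y)-g(z)-b(z)(\phi(y)-\phi(z)).
$$
When $R(g,b)$ is small, $b$ serves as a derivative of $g$ with respect to $\phi$. We will show that every Lipschitz function is uniformly close to one which has a H\"older derivative in this sense.

\begin{remark}
\label{r:tangents}
The function $\kappa$ is subadditive, so if it is not $o(N)$ then $\kappa(N)\ge cN$ for some $c>0$ and all $N$. Rescale nearly extremal $\delta$-chains, together with $\phi$, by the factor $(N\delta)^{-1}$. In the ultralimit we obtain a nonconstant Lipschitz curve in a level set. Conversely, given such a curve in an ultralimit of rescalings, approximating $N+1$ equally spaced points on it shows that $\kappa(N)\ge cN$. This justifies the equivalence stated in the introduction.
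\end{remark}

The first step uses an infimum over chains, a device familiar from the study of purely unrectifiable spaces \cite{Ba,AGPP}.

\begin{lemma}
\label{l:step}
There is $Q\ge1$ such that for every $1$-Lipschitz $g:X\to\R$ and every $s>0$ there are functions $\tilde g,b$ with
$$
|\tilde g-g|\le Qs,\qquad|b|\le Q,\qquad\LIP b\le Q/s,
$$
and $|R(\tilde g,b)(y,z)|\le d(y,z)/8$ whenever $d(y,z)\le s/Q$.
\end{lemma}

\begin{proof}
Let $\eta=1/(100M^2)$, and choose an integer $\ell\ge1$ with $2\kappa(\ell+1)\le\eta\ell$. Put
$$
c(y,z)=(\ell+1)|\phi(y)-\phi(z)|+\eta\,d(y,z).
$$
We claim that every $s$-chain $y_0,\dots,y_N$ satisfies
\begin{equation}
\label{e:chain}
d(y_0,y_N)\le\sum_{i=1}^Nc(y_{i-1},y_i)+\ell s.
\end{equation}
Cut the chain into consecutive blocks whose lengths lie in $[\ell s,(\ell+1)s)$, and a remainder of length less than $\ell s$. If $\phi$ oscillates by more than $s$ on a block, then the sum of $c$ over the block exceeds its length. Otherwise, group the steps of the block into runs with lengths in $[s,2s)$, the last run being possibly shorter. This produces a $2s$-chain with at most $\ell+1$ steps. The ends of the block are then at distance at most $2s\kappa(\ell+1)\le\eta\ell s$, which is again at most the sum of $c$ over the block. This proves (\ref{e:chain}).

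Let $g_1(y)$ be the infimum of $g(y_0)+\sum c(y_{i-1},y_i)$ over all $s$-chains ending at $y$. By (\ref{e:chain}), $g-\ell s\le g_1\le g$. Also
$$
|g_1(y)-g_1(z)|\le c(y,z)\qquad\text{if }d(y,z)\le s.
$$
Take a partition of unity $\{\chi_i\}$ at scale $s$, and define functions on $\R$ by
$$
h_i(t)=\inf_{z\in S_i}\bigl(g_1(z)+(\ell+1)|t-\phi(z)|\bigr).
$$
Then $h_i$ is $(\ell+1)$-Lipschitz, and $|h_i\circ\phi-g_1|\le\eta s$ on $S_i$. Let $H_i(t)$ be the mean of $h_i$ over the interval of radius $\eta s/(\ell+1)$ about $t$. Thus
$$
|H_i-h_i|\le\eta s,\qquad|H_i'|\le\ell+1,\qquad\LIP H_i'\le\frac{(\ell+1)^2}{\eta s}.
$$
If $Q\ge(2\ell+3)/\eta$, then $|H_i\circ\phi-g_1|\le3\eta s$ at all points within $s/Q$ of a point of $S_i$. Now put
$$
\tilde g=\sum_i\chi_i\,H_i\circ\phi,\qquad b=\sum_i\chi_i\,H_i'\circ\phi.
$$
The three bounds on $\tilde g-g$ and $b$ hold if $Q$ is large. Since $\sum\chi_i=1$,
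\begin{align*}
R(\tilde g,b)(y,z)={}&\sum_i\chi_i(z)\,R(H_i\circ\phi,H_i'\circ\phi)(y,z)\\
&+\sum_i(\chi_i(y)-\chi_i(z))\bigl(H_i(\phi(y))-g_1(y)\bigr).
\end{align*}
Suppose $d=d(y,z)\le s/Q$. In absolute value, the first sum is at most $(\ell+1)^2d/(\eta Q)$, and this is at most $d/16$ for large $Q$. The second has at most $2M$ nonzero terms, so it is at most $2M\cdot(Md/s)\cdot3\eta s\le d/16$.
\end{proof}

\begin{proposition}
\label{p:smooth}
There are $\alpha\in(0,1]$ and $C$ with the following property. For every $1$-Lipschitz $g$ and every $r>0$ there are $G,b$ with $|G-g|\le r$, such that for all $y,z$, writing $d=d(y,z)$,
\begin{equation}
\label{e:smooth}
|b(y)|\le C,\qquad|b(y)-b(z)|\le C(d/r)^\alpha,\qquad|R(G,b)(y,z)|\le Cd\,(d/r)^\alpha.
\end{equation}
\end{proposition}

\begin{proof}
Let $t=1/(64M^2Q)$ and $s_k=q^kr$, where $0<q\le t/Q$ is a small constant. We construct $g_k,b_k$ such that
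\begin{equation}
\label{e:ind}
|R(g_k,b_k)(y,z)|\le2^{-k}d,\qquad|b_k(y)-b_k(z)|\le2^{-k}\qquad\text{if }d\le s_k.
\end{equation}
Begin with $g_0=g$ and $b_0=0$.

Given $g_k,b_k$, take a partition of unity $\{\chi_i\}$ at scale $s_k/4$ and points $z_i\in S_i$. By (\ref{e:ind}), the function $g_k-b_k(z_i)\phi$ is $2^{1-k}$-Lipschitz on the closed ball $B_i$ of radius $s_k/2$ about $z_i$. Extend it from $B_i$ to a $2^{1-k}$-Lipschitz function $v_i$ on $X$. Apply Lemma \ref{l:step} to $2^{k-1}v_i$, with $s=ts_k$. We obtain $\tilde v_i,\beta_i$ with
$$
|\tilde v_i-v_i|\le\frac{2^{-k}s_k}{32M^2},\qquad|\beta_i|\le2^{1-k}Q,\qquad\LIP\beta_i\le\frac{2^{1-k}Q}{ts_k},
$$
and $|R(\tilde v_i,\beta_i)(y,z)|\le2^{-k-2}d$ for $d\le s_{k+1}$. Put
$$
g_{k+1}=g_k+\sum_i\chi_i(\tilde v_i-v_i),\qquad b_{k+1}=\sum_i\chi_i(b_k(z_i)+\beta_i).
$$

Let $d\le s_{k+1}$. If one of $y,z$ lies in $S_i$, then both lie in $B_i$, where $g_k-v_i=b_k(z_i)\phi$. Therefore
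\begin{align*}
R(g_{k+1},b_{k+1})(y,z)={}&\sum_i\chi_i(z)R(\tilde v_i,\beta_i)(y,z)\\
&+\sum_i(\chi_i(y)-\chi_i(z))(\tilde v_i-v_i)(y).
\end{align*}
Each of the two sums is at most $2^{-k-2}d$ in absolute value. Similarly,
\begin{align*}
b_{k+1}(y)-b_{k+1}(z)={}&\sum_i\chi_i(z)(\beta_i(y)-\beta_i(z))\\
&+\sum_i(\chi_i(y)-\chi_i(z))\bigl(b_k(z_i)-b_k(y)+\beta_i(y)\bigr).
\end{align*}
This is at most $2^{-k}\bigl(2Q/t+8M^2(1+2Q)\bigr)q$ in absolute value, and hence at most $2^{-k-1}$ if $q$ is small. So (\ref{e:ind}) holds for $k+1$.

We have $|g_{k+1}-g_k|\le2^{-k}s_k/32$ and $|b_{k+1}-b_k|\le(1+2Q)2^{-k}$. Hence there are limits $G,b$, with $|G-g_k|\le2^{-k}s_k$ and $|b-b_k|\le C2^{-k}$. Define $\alpha$ by $q^\alpha=1/2$. If $s_{k+1}<d\le s_k$, then $2^{-k}\le2(d/r)^\alpha$, and (\ref{e:smooth}) follows from (\ref{e:ind}). If $d>r$, it follows from $|G-g|\le r$ and $|b|\le C$.
\end{proof}

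\begin{corollary}
\label{c:bumps}
There is a constant $C$ with the following property. Let $\{\chi_i\}$ be a partition of unity at scale $r$. Then there are pairs $(g_i,b_i)$ which satisfy (\ref{e:smooth}) and vanish outside $S_i$, such that $0\le g_i\le r$, and for each $y$ there is an $i$ with $g_i(y)=r$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{p:smooth} to $r\chi_i/M$, with $r/(4M^2)$ in place of $r$. The resulting $G$ is Lipschitz, with a uniform constant. It is at most $r/(4M^2)$ outside $S_i$, and at least $3r/(4M^2)$ where $\chi_i\ge1/M$. Fix a smooth $\Phi:\R\to[0,1]$ which equals $0$ to the left of $1/(4M^2)$ and $1$ to the right of $3/(4M^2)$. Put
$$
g_i=r\,\Phi(G/r),\qquad b_i=\Phi'(G/r)\,b.
$$
By Taylor's formula, $R(g_i,b_i)(y,z)$ differs from $\Phi'(G(z)/r)R(G,b)(y,z)$ by at most $Cd\min(d/r,1)$. Since $\min(d/r,1)\le(d/r)^\alpha$, the estimates (\ref{e:smooth}) follow. Finally, at each point some $\chi_i$ is at least $1/M$.
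\end{proof}

\section{A multiplicative cascade and the proof of Theorem \ref{t:embed}}
\label{s:cascade}

The hypotheses of Section \ref{s:smooth} pass to subsets with the same constants. So it suffices to embed a finite $X$, with distortion bounded in terms of these constants. We do this by constructing a random function $f:X\to\R$ such that $\E|f(y)-f(z)|$ is comparable to $d(y,z)$.

Let $r_k=2^{-k}\diam X$, and choose $T$ so that $r_{T-1}$ is less than every nonzero distance in $X$. For $0\le k<T$ apply Corollary \ref{c:bumps} at scale $r_k$. This gives sets $S_{k,i}$ and pairs $(g_{k,i},b_{k,i})$. Choose points $z_{k,i}\in S_{k,i}$, and let $\zeta_{k,i}$ be independent uniform random signs. For a small constant $\eps>0$, put $a_0=1$ and define
\begin{align*}
a_{k+1}&=a_k+\eps\sum_i\zeta_{k,i}\,a_k(z_{k,i})\,b_{k,i},\\
f&=\phi+\eps\sum_{k<T}\sum_i\zeta_{k,i}\,a_k(z_{k,i})\,g_{k,i}.
\end{align*}
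Thus $a_k$ is the derivative, with respect to $\phi$, of the $k$th partial sum of $f$. It depends only on the signs of levels less than $k$. In particular $\E\,a_k(y)=1$ for all $k$ and $y$.

\begin{lemma}
\label{l:positive}
If $\eps$ is small enough, depending only on $M,C,\alpha$, then for all choices of signs and all $k,y,z$,
$$
a_k>0,\qquad|\log a_k(y)-\log a_k(z)|\le(d(y,z)/r_k)^\alpha.
$$
\end{lemma}

\begin{proof}
Assume this for $k$, and write $a_{k+1}=a_k(1+\eps w)$, where
$$
w(y)=\sum_i\zeta_{k,i}\frac{a_k(z_{k,i})}{a_k(y)}\,b_{k,i}(y).
$$
On $S_{k,i}$ the quotient is at most $e$, so $|w|\le eMC$.

Suppose $d=d(y,z)\le r_k$. At most $2M$ indices contribute to $w(y)-w(z)$. For these, $y$ and $z$ are within $2r_k$ of $z_{k,i}$. So the two quotients are at most $e^2$, and they differ by at most $e^2(d/r_k)^\alpha$. It follows that
$$
|w(y)-w(z)|\le C_1(d/r_k)^\alpha,\qquad C_1=4e^2MC.
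$$
The same bound holds for $d>r_k$, because $|w|\le eMC$.

Choose $\eps$ with $2\eps C_1\le2^\alpha-1$. Then $|\eps w|\le1/2$, so $a_{k+1}>0$, and
$$
|\log a_{k+1}(y)-\log a_{k+1}(z)|\le(1+2\eps C_1)(d/r_k)^\alpha\le(d/r_{k+1})^\alpha.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:embed}]
By Lemma \ref{l:positive}, $\E|a_k(y)|=1$ for all $k$ and $y$. Let $y\ne z$ and $d=d(y,z)$, and choose $j$ with $r_j<d\le r_{j-1}$. From the definitions,
\begin{align*}
f(y)-f(z)={}&a_j(z)(\phi(y)-\phi(z))\\
&+\eps\sum_{k<j}\sum_i\zeta_{k,i}\,a_k(z_{k,i})\,R(g_{k,i},b_{k,i})(y,z)\\
&+\eps\sum_{j\le k<T}\sum_i\zeta_{k,i}\,a_k(z_{k,i})\,(g_{k,i}(y)-g_{k,i}(z)).
\end{align*}
At each level at most $2M$ indices contribute. Hence
$$
\E|f(y)-f(z)|\le d+2\eps MC\,d\sum_{k<j}(d/r_k)^\alpha+2\eps M\sum_{k\ge j}r_k\le C'd.
$$

For the lower bound, choose $i$ with $g_{j,i}(y)=r_j$. Since $d>r_j$, we have $z\notin S_{j,i}$, and so $g_{j,i}(z)=0$. Multiply the definition of $f$ by $\zeta_{j,i}$ and take expectations. A term of level $k>j$ contributes $0$, because its own sign is independent of its other factors and of $\zeta_{j,i}$. Every other term, except the one indexed by $(j,i)$, is independent of $\zeta_{j,i}$ and also contributes $0$. Therefore
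$$
\E|f(y)-f(z)|\ge\E\bigl[\zeta_{j,i}(f(y)-f(z))\bigr]=\eps r_j\,\E\,a_j(z_{j,i})=\eps r_j\ge\eps d/2.
$$
Thus the map sending $y$ to the random variable $f(y)$ is an embedding in $L_1$ with distortion at most $2C'/\eps$.
\end{proof}

\section{Inverse limits of cube complexes and the proof of Theorem \ref{t:cubes}}
\label{s:cubes}

\subsection{Admissible systems}
Fix an integer $m\ge2$. An {\bf admissible system over $\R^n$} is an inverse system $X_0\leftarrow X_1\leftarrow\cdots$ of connected cube complexes, with path metrics $d_k$ and measures $\mu_k$, in which $X_0$ is $\R^n$ with its unit cubulation and Lebesgue measure, and which satisfies the axioms of \cite[Section 11]{CK5}. These are as follows, with bounds independent of $k$.
\begin{enumerate}
\item $X_k$ is a union of $n$-cubes of side $m^{-k}$, and its links have bounded size.
\item The map $X_{k+1}\to X_k$ is open. It takes each face isometrically to a face of the subdivision $X_k'$ of mesh $m^{-k-1}$.
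\item Any two points in a fiber of this map are joined by a gallery of bounded length.
\item On each $n$-cube $\mu_k$ is a multiple of Lebesgue measure, and adjacent cubes have comparable measures.
\item $\mu_{k+1}$ pushes forward to $\mu_k$.
\item Let $c$ be a codimension one face of $X_{k+1}$, and let $Q$ be an $n$-cube of $X_k'$ containing its image. The fraction of the measure over $Q$ which is carried by cubes containing $c$ does not depend on $Q$.
\end{enumerate}
The inverse limit $(X,d,\mu)$ is a PI space \cite[Section 11]{CK5}. Let $\pi_k:X\to X_k$ be the projection, and write $\phi$ for the projection of $X$, or of any $X_k$, to $\R^n$. The map $\pi_k$ is $1$-Lipschitz and changes distances by $O(m^{-k})$. By (2), a piecewise linear path in $X_k$ can be lifted to each later stage, and hence to $X$, with prescribed initial point and the same length. We call the system {\bf periodic} if the translation action of $\Z^n$ lifts to compatible cellular isometric actions on the $X_k$.

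For $\xi\in\R^n$ and $y,z\in X_k$, let $\delta_{\xi,k}(y,z)$ be the infimum of the total variation of $\xi\cdot\phi$ along piecewise linear paths from $y$ to $z$. For $y,z\in X$ put
$$
\delta_\xi(y,z)=\lim_{k\to\infty}\delta_{\xi,k}(\pi_ky,\pi_kz).
$$
The sequence is nondecreasing, and $|\xi\cdot(\phi(y)-\phi(z))|\le\delta_\xi(y,z)\le|\xi|\,d(y,z)$. Lifting a path and then moving to the desired point of the fiber gives
\begin{equation}
\label{e:delta}
\delta_\xi(y,z)\le\delta_{\xi,k}(\pi_ky,\pi_kz)+C|\xi|m^{-k}.
\end{equation}
We let $X_\xi$ be the metric space associated with the pseudometric $\delta_\xi$.

\begin{lemma}
\label{l:chart}
The pair $(X,\phi)$ is a chart. If $u$ is Lipschitz and $Du\in[-\xi,\xi]$ a.e., then $|u(y)-u(z)|\le\delta_\xi(y,z)$ for all $y,z$.
\end{lemma}

\begin{proof}
Let $u$ be $L$-Lipschitz, and let $u_k:X_k\to\R$ be its maximum over the fibers of $\pi_k$. By path lifting, $u_k$ is $L$-Lipschitz. Also $u_k\circ\pi_k\to u$ uniformly. By Rademacher's theorem, $u_k\circ\pi_k$ is differentiable a.e.\ with respect to $\phi$, with derivative $(\nabla u_k)\circ\pi_k$. Weak* continuity, applied in any atlas, shows that the differential of $u$ also lies a.e.\ in the span of the differentials of the coordinates of $\phi$. Since $\Lip(\xi\cdot\phi)=|\xi|$ everywhere, $(X,\phi)$ is a chart.

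For the second claim we use averaging over fibers, as in \cite[Section 5]{CK5}. Let $\mathcal L_k$ consist of the families of $L$-Lipschitz functions, one on each closed $n$-cube of $X_k$, which agree on common codimension one faces. Averaging an element of $\mathcal L_{k+1}$ over the fibers gives an $L$-Lipschitz function on each $n$-cube of $X_k'$. By (6), these functions agree on codimension one faces. So averaging maps $\mathcal L_{k+1}$ to $\mathcal L_k$, and by (4) it commutes with $\nabla$.

Average $u_j$ down to $X_k$ and let $j\to\infty$. We find that the fiber average $\bar u_k$ of $u$ belongs to $\mathcal L_k$, and that $\nabla\bar u_k$ is the fiber average of $Du$. Thus $\nabla\bar u_k\in[-\xi,\xi]$. So on each $n$-cube, $\bar u_k$ is a $1$-Lipschitz function of $\xi\cdot\phi$.

Call a segment in $\R^n$ generic if it misses the codimension two skeleta of all the grids $m^{-k}\Z^n$. Along any lift to $X_k$ of a generic segment $[a,a']$, the function $\bar u_k$ is well defined and changes by at most $|\xi\cdot(a-a')|$. Letting $k\to\infty$, we get the same bound for $u$ along any lift to $X$. Taking maxima over fibers gives
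$$
|u_k(y)-u_k(z)|\le|\xi\cdot(\phi(y)-\phi(z))|
$$
whenever $y,z$ lie in one $n$-cube of $X_k$ and $[\phi(y),\phi(z)]$ is generic. By continuity this holds for all $y,z$ in the cube. Hence $u_k$ is $1$-Lipschitz with respect to $\delta_{\xi,k}$. Now let $k\to\infty$.
\end{proof}

\subsection{Rational and irrational directions}

\begin{lemma}
\label{l:rational}
If $\xi\in\Z^n\setminus\{0\}$, then $\xi\cdot\phi$ induces a Lipschitz light map $X_\xi\to\R$.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_N$ be a $\delta$-chain for $\delta_\xi$, on which $\xi\cdot\phi$ oscillates by at most $\delta$. We must show that $\delta_\xi(y_0,y_N)\le C\delta$, with $C$ independent of $N$ and $\delta$. If $4\delta\ge1$, this follows from (\ref{e:delta}) with $k=0$.

Otherwise choose $k$ with $4\delta<m^{-k}\le4m\delta$. Then $\pi_ky_0$ and $\pi_ky_N$ are joined by a piecewise linear path, along which $\xi\cdot\phi$ stays in an interval $J$ of length $4\delta$. Let $t_0$ be the point of $m^{-k}\Z$ in $J$ if there is one, and any point of $J$ otherwise. The image of a closed face of $X_k$ under $\xi\cdot\phi$ is an interval with endpoints in $m^{-k}\Z$. So every face which meets the path also meets the level set $\{\xi\cdot\phi=t_0\}$, and it does so in a convex set.

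Consecutive cubes along the path share a face which meets the path. Hence their slices at level $t_0$ intersect, and the union of all these slices has $\delta_{\xi,k}$-diameter $0$. Each end of the path is within $4\delta$ of this union. So $\delta_{\xi,k}(\pi_ky_0,\pi_ky_N)\le8\delta$, and (\ref{e:delta}) completes the proof.
\end{proof}

\begin{lemma}
\label{l:irrational}
If the system is periodic and $\xi$ is not a multiple of an integer vector, then $\delta_\xi(y,z)=|\xi\cdot(\phi(y)-\phi(z))|$.
\end{lemma}

\begin{proof}
Fix $k$. Let $Z$ be the metric space associated with $(X_k,\delta_{\xi,k})$, and let $\tau:Z\to\R$ be the $1$-Lipschitz map induced by $\xi\cdot\phi$. Path lifting gives two facts. First, for $z\in Z$ and $t\in\R$ there is a point of $\tau^{-1}(t)$ at distance $|t-\tau(z)|$ from $z$. Second, if $\xi\cdot a=t$, then every point of $\tau^{-1}(t)$ is represented by a point of $\phi^{-1}(a)\subset X_k$. So the fibers of $\tau$ have bounded cardinality. By the first fact, it suffices to show that $\tau$ is injective.

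Suppose that the largest cardinality of a fiber is $N\ge2$, and that it is attained at $t_0$. Let $\eps$ be the least distance between distinct points of $\tau^{-1}(t_0)$. By the first fact and maximality, if $|t-t_0|<\eps/4$ then $\tau^{-1}(t)$ consists of exactly $N$ points, which are $\eps/2$-separated. The group $\Z^n$ acts on $Z$ by isometries, covering the translations of $\R$ by the dense subgroup $\xi\cdot\Z^n$. Hence every fiber consists of $N$ points which are $\eps/2$-separated.

Using the first fact again, we see that the balls of radius $\eps/8$ about the points of $\tau^{-1}(t)$ partition the preimage of $(t-\eps/8,t+\eps/8)$, and that each maps isometrically onto this interval. Thus $\tau$ is an $N$-sheeted covering of $\R$. This is impossible, since $Z$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cubes}]
Clearly (1) implies (2). By Lemma \ref{l:rational}, (3) implies (4). By Theorem \ref{t:embed}, or by \cite{CK4}, (4) implies (1).

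Assume (2). By Corollary \ref{c:ss} and Lemma \ref{l:chart}, there is a finite measure $\sigma$ on $S^{n-1}$ such that
$$
d\le\int\delta_\xi\,d\sigma(\xi).
$$
Let $\mathcal R$ be the countable set of unit vectors which are multiples of integer vectors. Choose a finite $\mathcal R_0\subset\mathcal R$ with $\sigma(\mathcal R\setminus\mathcal R_0)\le1/2$. Since $\delta_\xi\le d$, the set $\mathcal R\setminus\mathcal R_0$ contributes at most $d/2$ to the integral. For $\xi\notin\mathcal R$, Lemma \ref{l:irrational} gives $\delta_\xi\le\delta_{e_1}+\dots+\delta_{e_n}$, where the $e_l$ are the coordinate vectors. Therefore
$$
d\le2\sigma(S^{n-1})\Bigl(\sum_{\xi\in\mathcal R_0}\delta_\xi+\sum_{l=1}^n\delta_{e_l}\Bigr).
$$
Rescaling the elements of $\mathcal R_0$ to be integer vectors, we obtain (3).
\end{proof}

\section{Examples}
\label{s:examples}

\subsection{Higher dimensional Laakso spaces}
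Let $A\subset\R^n$ be a nonempty $\Z^n$-invariant union of closed $(n-1)$-faces of the grid $m^{-1}\Z^n$. Assume that none of these faces lies in a hyperplane $\{x_l=a\}$ with $a\in\Z$. Put $X_0=\R^n$. Form $X_{k+1}$ by gluing two copies of $X_k'$ along $\phi^{-1}(m^{-k}A)$, giving each copy half of the measure. The limit $X(A)$ is the quotient of $\R^n\times\{0,1\}^{\{0,1,2,\dots\}}$ in which the digit $w_k$ is forgotten over $m^{-k}A$.

Each face of $m^{-k}A$ lies in a hyperplane $\{x_l=a\}$ with $a\in m^{-k-1}\Z\setminus m^{-k}\Z$. Parallel hyperplanes belonging to levels $k<k'$ are therefore at least $m^{-k'-1}$ apart. It follows that
\begin{equation}
\label{e:few}
\dist(x,m^{-k}A)\le m^{-j}\quad\text{for at most $n$ values of }k\le j-3.
\end{equation}
In particular the links are bounded. Axiom (3) holds because $A$ contains a face in each unit cube. The fraction in Axiom (6) is $1$ for glued faces and $1/2$ for the others. The remaining axioms are clear, so the system is admissible and periodic.

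A path from $(x,w)$ to $(x',w')$ must pass over $m^{-k}A$ whenever $w_k\ne w_k'$, and one can change this digit by going to $m^{-k}A$ and back. By (\ref{e:few}), and since $\dist(x,m^{-k}A)\le\sqrt n\,m^{-k}$, boundedly many of the numbers $\dist(x,m^{-k}A)$ lie in any one interval $(m^{-j-1},m^{-j}]$. So any sum of these numbers is comparable to its largest term, and
\begin{equation}
\label{e:metric}
d\bigl((x,w),(x',w')\bigr)\asymp|x-x'|+\sup_{w_k\ne w_k'}\dist(x,m^{-k}A).
\end{equation}
Given a point $(x,w)$, choose $a_k\in\Z^n$ within $\sqrt n$ of $m^kx$, and put
$$
h_k(x',w')=\bigl(m^{-k}(x'+a_k),\,w_0\cdots w_{k-1}w'\bigr).
$$
These maps satisfy Definition \ref{d:ss} with $\lambda_k=m^{-k}$. Indeed, (1) follows from (\ref{e:metric}), and (2) is clear. For (3), note that $(h_k)_*\mu\le(2m^n)^k\mu$, while balls of radius $m^{-k}$ have measure $O((2m^n)^{-k})$. So $X(A)$ is self-similar.

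\begin{proof}[Proof of Corollary \ref{c:laakso}]
The condition on $\Xi$ says that
\begin{equation}
\label{e:hull}
A=\bigcap_{\xi\in\Xi}A_\xi,\qquad\text{where }A_\xi=\{x\mid\xi\cdot x\in\xi\cdot A\}.
\end{equation}
Suppose $X(A)$ embeds in $L_1$, and let $\Xi$ be given by (3) of Theorem \ref{t:cubes}. Let $x\notin A$, and let $y,z$ be points over $x$ which differ only in the digit $w_0$. Then $y\ne z$, so $\delta_\xi(y,z)>0$ for some $\xi\in\Xi$. But going from $x$ to any $a\in A$ and back shows that $\delta_\xi(y,z)\le2|\xi\cdot(x-a)|$. Hence $x\notin A_\xi$, and (\ref{e:hull}) holds.

Conversely, assume (\ref{e:hull}). Each $A_\xi$ is a periodic, locally finite union of closed slabs, possibly degenerate. We claim that
\begin{equation}
\label{e:hoffman}
\dist(x,A)\le C\max_{\xi\in\Xi}\dist(x,A_\xi).
\end{equation}
By periodicity we may take $x\in[0,1]^n$. For each $\xi$ choose a slab $P_\xi\subset A_\xi$ nearest to $x$. Only finitely many collections $\{P_\xi\}$ occur. If the $P_\xi$ have a common point, then (\ref{e:hoffman}) follows from Hoffman's estimate \cite{Ho}: the distance to a nonempty intersection of finitely many polyhedra is at most a constant times the largest distance to one of them. If not, $\max_\xi\dist(\cdot,P_\xi)$ has a positive minimum on $[0,1]^n$, and (\ref{e:hoffman}) is trivial.

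Now if $w_k\ne w_k'$, then $\delta_\xi((x,w),(x',w'))\ge|\xi|\dist(x,m^{-k}A_\xi)$. Combining this with (\ref{e:metric}) and the rescalings of (\ref{e:hoffman}), we obtain (3) of Theorem \ref{t:cubes} for the vectors in $\Xi\cup\{e_1,\dots,e_n\}$.
\end{proof}

For example, let $n=2$. If $A$ consists of the translates of a single edge, then it is a product of two subsets of $\R$, and $X(A)$ embeds in $L_1$. If $A$ contains two edges which meet at a right angle, then every line through a point just inside the corner meets $A$. In that case no subset of $X(A)$ of positive measure embeds in $L_1$. The space of \cite{LeSi} is of a similar nature.

\subsection{Carnot groups}
We indicate how the nonembedding theorems of \cite{CK2,EGLNN} follow. A Carnot group is self-similar, with $\phi$ the abelianization map, $D$ the horizontal gradient, and $h_k$ a dilation followed by a left translation. Suppose $Du\in[-\xi,\xi]$, and put $\|g\|=\sup_y|u(yg)-u(y)|$. This is subadditive, and $\|\exp V\|\le|\xi\cdot V|$ for horizontal $V$.

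If the step is $s\ge2$, the top layer is spanned by iterated brackets of horizontal vectors $V_1,\dots,V_s$, at least one of which is orthogonal to $\xi$. The corresponding commutator of the elements $\exp(t_iV_i)$ depends only on the product $t_1\cdots t_s$. Keep this product fixed, and let $t_i\to0$ for all $i$ except one with $\xi\cdot V_i=0$. This shows that $\|\cdot\|$ vanishes on the top layer. By induction on $s$, $u$ factors through $\phi$, and so $|u(y)-u(z)|\le|\xi\cdot(\phi(y)-\phi(z))|$. By Corollary \ref{c:ss}, a Carnot group which embeds in $L_1$ is abelian.

\subsection{The Kleiner-Schioppa space}
We recall the facts that we need about the two-dimensional example of \cite[Sections 2 and 3]{KS}. Let $v$ be their vertical subdivision parameter, and let $\gamma=\log4/\log v<1$. The space $X$ is doubling. It is a quotient of $\R^2$, and the quotient map is Lipschitz for the metric $|\Delta x|+|\Delta y|^\gamma$. The coordinate $x$ descends to a $1$-Lipschitz function.

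The $j$-cells are the rectangles of the $4^{-j}\times v^{-j}$ grid. The identifications of level $i$ take place on the lines with $x\in4^{-i}\Z\setminus4^{1-i}\Z$. They glue certain vertical edges of $i$-cells to adjacent ones by translation, and each equivalence class has diameter at most $2v^{-i}$. By the distance estimate in \cite[Section 2]{KS}, two points at distance at most $4^{-j}$ are joined by a sequence of at most three $j$-cells, in which consecutive cells meet after the identifications of levels at most $j$.

\begin{proposition}
The function $x$ is asymptotically light. Hence $X$ bilipschitz embeds in $L_1$.
\end{proposition}

\begin{proof}
Consider a $\delta$-chain $p_0,\dots,p_N$ on which $x$ oscillates by at most $\delta$, and let $4^{-j-1}<\delta\le4^{-j}$. We get a sequence of at most $3N$ $j$-cells, lying in a vertical strip of width $7\cdot4^{-j}$. This strip contains at most one line $x=x_0$ with $x_0\in4^{2-j}\Z$. If there is none, take any vertical line in the strip. On the other lines of the strip, identifications of level at most $j$ change $y$ by at most $2v^{1-j}$.

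Let $\Gamma$ be the quotient of the chosen line by its identifications of level at most $j$, with the path metric induced by $|dy|$. Project lifts of $p_0$ and $p_N$ horizontally to the line. This moves them by $O(\delta)$ in $X$, and the projections are at distance at most $\ell=CNv^{-j}$ in $\Gamma$.

We claim that their distance in $X$ is $O(\ell^\gamma)$. This is clear if $\Gamma$ is the line itself. Otherwise $\Gamma$ is a graph with edges of length $v^{-i}$, for some $i$. If $\ell<v^{-i}$, a geodesic between the two points consists of at most two pieces, each the image of an interval of length at most $\ell$. If $\ell\ge v^{-i}$, the geodesic passes through $O(\ell v^i)$ vertices, so the two points are at distance $O(\ell)$ on the line. In both cases the claim follows.

Thus $d(p_0,p_N)\le CN^\gamma\delta$, i.e.\ $\kappa(N)\le CN^\gamma$. Now apply Theorem \ref{t:embed}.
\end{proof}

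\begin{remark}
\label{r:null}
The hypothesis of Theorem \ref{t:embed} concerns all curves, whereas Theorem \ref{t:diff} sees only almost every point. Some such discrepancy is unavoidable. The completed uniformized hyperbolic filling of a closed ball in the Heisenberg group is a PI space \cite{BBS}. Its measure is carried by a graph, so its analytic dimension is $1$. Yet it contains a bilipschitz copy of the ball as a null set, and so does not embed in $L_1$. We do not know whether a doubling space must embed in $L_1$ if no measure on any limit of its rescalings has two independent Alberti representations.
\end{remark}

\end{document}
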